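\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cZ{{\mathcal Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Nklt}{Nklt}

\begin{document}

\title{Connectedness of Non-klt Loci in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Koll\'ar--Shokurov connectedness theorem for log smooth
pairs in every dimension and every positive characteristic. We deduce
the connectedness principle, and inversion of adjunction, for
arbitrary pairs whenever the relevant log resolution exists. The proof
uses deformations of arcs in place of vanishing theorems and the
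minimal model program.
\end{abstract}

\section{Introduction}

Let $X$ be a normal variety over an algebraically closed field $k$,
and let $\Delta$ be an effective $\Q$-divisor such that $K_X+\Delta$
is $\Q$-Cartier. One calls $(X,\Delta)$ a {\it pair}. For a proper
birational morphism $\pi:X'\to X$ with $X'$ normal, write
$K_{X'}+\Delta'=\pi^*(K_X+\Delta)$, and let $\Delta'^{\ge1}$ be the
union of the components of $\Delta'$ with coefficient at least $1$.
The union of all the sets $\pi(\Delta'^{\ge1})$ is the {\it non-klt
locus} $\Nklt(X,\Delta)$. Suppose that $f:X\to Z$ is projective with
$f_*\cO_X=\cO_Z$, and that $-(K_X+\Delta)$ is $f$-nef and $f$-big. In
characteristic zero, the connectedness principle of Shokurov \cite{Sh}
and Koll\'ar \cite[Theorem 17.4]{Ko} says that $\Nklt(X,\Delta)$ meets
each fibre of $f$ in a connected set. (The empty set counts as
connected.) It is the source of inversion of adjunction and of much of
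what is known about log canonical centres.

\medskip

The usual proof rests on the Kawamata--Viehweg vanishing theorem,
which fails in characteristic $p>0$ by \cite{Ra}. There the principle
is known for surfaces \cite{Ta}. For threefolds with $p>5$ it was
obtained by Birkar \cite{Bi} and by Nakamura and Tanaka \cite{NT}; see
also \cite{FW}. The threefold results rely on the minimal model
program. To our knowledge, the following has remained open in general
dimension, even when $X$ is smooth and $\Delta$ has simple normal
crossings.

\medskip

\noindent{\bf Open Question.} {\it Does the connectedness principle
hold in characteristic $p>0$?}

\medskip

We show that, resolution of singularities apart, the answer is yes.
From now on $k$ is algebraically closed of characteristic $p>0$. The
first theorem is the counterpart, for projective morphisms, of
\cite[Theorem 5.48]{KM}.

\begin{thm}
\label{thm:1} Let $g:W\to Y$ be a projective birational morphism of
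varieties over $k$, with $W$ smooth and $Y$ normal. Let $E=\sum E_l$
be a simple normal crossing divisor on $W$ which supports an effective
divisor $G$ with $-G$ $g$-ample. Let $B=\sum b_lE_l$ be a $\Q$-divisor
such that $g_*B\ge0$ and $-(K_W+B)$ is $g$-nef. Then
$B^{\ge1}\cap g^{-1}(y)$ is connected for every closed point $y\in Y$.
\end{thm}

By a {\it log resolution} of $(X,\Delta)$ we mean a projective
birational morphism $\pi:X'\to X$, with $X'$ smooth, together with a
simple normal crossing divisor which contains the exceptional locus
and the strict transform of $\Delta$, and which supports an effective
divisor whose negative is $\pi$-ample. The last requirement is
automatic if $X$ is $\Q$-factorial, or if $\pi$ is a composition of
blow-ups with centres of codimension at least two.

\begin{thm}
\label{thm:2} Let $(X,\Delta)$ be a pair over $k$, and let $f:X\to Z$
be a projective morphism of varieties with $f_*\cO_X=\cO_Z$ such that
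$-(K_X+\Delta)$ is $f$-nef and $f$-big. Assume that $(X,\Delta+D)$ has
a log resolution for some effective $\Q$-Cartier divisor $D$ such that
$-(K_X+\Delta+D)$ is $f$-ample. Then $\Nklt(X,\Delta)$ meets every
closed fibre of $f$ in a connected set.
\end{thm}

Locally on $Z$ such a divisor $D$ exists by Kodaira's lemma, and in
the $f$-ample case one takes $D=0$. The only additional hypothesis is
thus the existence of a resolution. We have not been able to remove
it. It is satisfied in dimension at most three, for every $p$, by
\cite{CP}.

\medskip

As in characteristic zero, connectedness gives inversion of
adjunction. The last assertion below cannot be improved to normality,
in view of the examples of Cascini and Tanaka \cite{CT}.

\begin{thm}
\label{thm:3} Let $(X,P+\Delta)$ be a pair over $k$ having a log
resolution, where $P$ is a prime divisor not occurring in $\Delta$.
Let $P^\nu$ be the normalization of $P$ and let $\Delta_{P^\nu}$ be
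the different. If $(P^\nu,\Delta_{P^\nu})$ is klt, then $(X,P+\Delta)$
is plt near $P$, and $P^\nu\to P$ is bijective.
\end{thm}

To prove Theorem \ref{thm:1}, we let two arcs collide, one from each
of two supposed components, and count dimensions. Several of the tools
are borrowed. The reading of discrepancies as codimensions of spaces
of arcs comes from Denef and Loeser \cite{DL} and from Ein,
Musta\c{t}\u{a} and Yasuda \cite{EMY}; see Zhu \cite{Zh} for
characteristic $p$. Our finite dimensional model for deformations of
arcs is a variant of Drinfeld's \cite{Dr}. Such deformations are the
wedges of Lejeune-Jalabert \cite{LJ}, and colliding points is the
fusion of Beilinson and Drinfeld \cite{BD}. The use of Frobenius to
make a genus term negligible is Mori's \cite{Mo}.

\section{Proof of Theorem \ref{thm:1}}

Suppose that the theorem fails at $y$. We may enlarge $k$ and so take
it to be uncountable. Using the Stein factorization of
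$B^{\ge1}\to Y$, we replace $Y$ by a connected affine \'etale
neighbourhood of $y$ over which $B^{\ge1}$ is a disjoint union of two
reduced divisors $N_1$ and $N_2$, both meeting $g^{-1}(y)$. Put
$n=\dim Y$, so that $n\ge2$. Let $U\subset W$ be the complement of the
exceptional locus. Then $Y\setminus g(U)$ has codimension at least two
and contains $y$, and $B$ is effective on $U$. Also
$W\setminus U\subset E$, because $G$ is negative on every contracted
curve.

Replacing $G$ by $jG+E$ with $j$ large, we may assume that all the
coefficients of $G$ are positive integers and that the sheaves
$\cO_W(-G-N_i)$ are globally generated. We then replace $B$ by
$B+\varepsilon G$ for a small rational $\varepsilon>0$. Now $-(K_W+B)$
is ample, $b_l>1$ for the components of $N_1+N_2$, and $b_l<1$ for the
other components of $E$.

\medskip

The {\it type} $m$ of an arc $\gamma:\Spec k[[t]]\to W$ not contained
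in $E$ is the linear function $m(\Theta)=\ord_t\gamma^*\Theta$ on
$\Q$-divisors $\Theta$ supported on $E$. We call such a divisor $B'$
{\it admissible} if it is effective on $U$ and $-(K_W+B')$ is ample,
and we put
$$
A_{B'}(m)=m(E-B'),\qquad A(m)=A_B(m).
$$
If $A(m)<0$, then $m(N_i)>0$ for exactly one $i$. We then say that $m$
{\it belongs to} $N_i$, and we have
\begin{equation}
\label{eq:belong} A(m)\ge-b\,m(N_i),\qquad\text{where }b=\max b_l.
\end{equation}

Our first task is to parametrize deformations of arcs by a scheme of
finite type. Choose a finite, generically \'etale morphism
$x=(x_1,\ldots,x_n):Y\to\A^n$, and a primitive element $z\in\cO(Y)$
with monic minimal polynomial $F(x,z)$. Let $V$ be the hypersurface
$F=0$. The morphism $W\to V$ is projective and birational, so it is
the blow-up of a non-zero ideal $\mathfrak b$. Let $J$ be the divisor
of $\theta=dx_1\wedge\cdots\wedge dx_n$ on $W$. Every non-zero ideal
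of $\cO(V)$ contains a non-zero element of $k[x]$. We can therefore
choose $0\ne h_0\in\mathfrak b\cap k[x]$ such that $h=h_0F_z$
satisfies
\begin{equation}
\label{eq:h} \Div_W(h)\ge E+J.
\end{equation}
Here $F_z=\partial F/\partial z$. The map $W\to V$ is an isomorphism
over $\{h\ne0\}$. We only consider arcs on which $h$ is not
identically zero. By properness, such arcs on $V$ and on $W$ are the
same thing.

\medskip

By a {\it family of curves} we mean a flat quasi-projective morphism
$\cC\to T$ of relative dimension one, where $T$ is a smooth curve with
a point $0$, the fibre $C_0$ is reduced, and the other fibres $C_s$
are smooth. A {\it germ of degree $d$} over a $T$-scheme $T'$ consists
of an effective Cartier divisor $D\subset\cC\times_TT'$, finite and
flat of degree $d$ over $T'$, with ideal $I$, together with sections
$x$ of $(\cO/I^4)^n$ and $z$ of $\cO/I^2$ such that
\begin{equation}
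\label{eq:germ} h(x,z)\ \text{generates}\ I/I^2,\qquad
h_0(x)F(x,z)\equiv0\pmod{I^3}.
\end{equation}
The first condition makes the second independent of the lift of $z$.
Germs of degree $d$ are parametrized by a locally closed subscheme
$\cM_d$ of a vector bundle over an open subset of the relative Hilbert
scheme. We write $\cM=\coprod_d\cM_d$, and we use the same language
for a single reduced curve.

\begin{lem}
\label{lem:1} Consider a germ over an algebraically closed field or
over $k[[u]]$, and let $\widehat\cO$ be the completion along $D$.

{\rm (a)} Every lift of $x$ to $\widehat\cO^n$ extends uniquely to a
morphism $\Spec\widehat\cO\to V$ with the given $z$ modulo $I^2$. Over
a field we thus obtain an arc on each branch of the curve at each
point of $D$.

{\rm (b)} The centres on $W$ of these arcs, their types and their
orders along $J$ do not depend on the lift.

{\rm (c)} Let the germ be defined over $k[[u]]$, with smooth generic
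curve, and fix a lift. Let $\rho$ be a regular function on $\{h\ne0\}$
which is not identically zero on any arc of the special fibre. Then
the sum of the orders of $\rho$ on the arcs of the special fibre is at
least the corresponding sum for the geometric generic fibre.
\end{lem}

\begin{proof}
Take any lifts of $x$ and $z$. Then $h$ generates $I$ and is not a
zero divisor, so \eqref{eq:germ} gives $F=F_zh^2e$ with
$e\in\widehat\cO$. After division by $F_zh^2$, the equation
$F(x,z+h^2w)=0$ takes the form $e+w+hw^2Q(w)=0$, where $Q$ is a
polynomial. This has a unique solution $w$, which proves (a).

For (b) we may pull back to the normalization of the curve. Changing
$x$ by elements of $I^4$ changes $w$ by an element of $I$, so the map
to $V$ is determined modulo $I^3$. Since $h\in\mathfrak b$, its lift
to the blow-up $W$ is determined modulo $I^2$. By \eqref{eq:h}, this
determines the orders in question.

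For (c), write $\rho=\rho_1/h^j$ with $\rho_1\in\cO(V)$. The ring
$\widehat\cO/(\rho_1)$ is finite and free over $k[[u]]$. Its rank is
the sum of the orders of $\rho_1$ on the special arcs, and is at least
the sum on the generic arcs. For $h$, both sums equal $d$.
\end{proof}

Let $c_1,\ldots,c_r$ be distinct points of a smooth curve and let
$m_1,\ldots,m_r$ be types. We say that a germ {\it has marks}
$(c_i,m_i)$ if it has an arc of type $m_i$ at $c_i$ whenever
$m_i\ne0$, and all its other arcs are centred in $U$. Marks of type
$0$ are thus ignored. These conditions, like those prescribing orders
along $J$, define constructible subsets of $\cM_d$. Indeed, such a
subset is the image of a constructible set of maps $4D\to W$.

A morphism $\phi:\Spec k[[u,t]]\to V$ whose restriction to $u=0$ is an
arc $\gamma$ defines a germ over $k[[u]]$, with $D=\Div(\phi^*h)$. We
write
$$
\gamma\succ m
$$
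if $\phi$ can be chosen so that the geometric generic fibre of this
germ has the single mark $(0,m)$. This relation does not depend on the
parametrization of $\gamma$. It holds if $m$ is the type of $\gamma$,
and it implies $\gamma(t^p)\succ pm$. If $\gamma\succ m$ and $\gamma$
has type $\tau$, then
\begin{equation}
\label{eq:upper} m(E)\le\ord_\gamma h,\qquad m(G+N_i)\le\tau(G+N_i).
\end{equation}
The first inequality follows from \eqref{eq:h}. The second follows
from Lemma~\ref{lem:1}(c), applied to a section of $\cO_W(-G-N_i)$
which generates this sheaf at the centre of $\gamma$.

\begin{lem}
\label{lem:2} A germ on a smooth curve lies in the closure of the set
of germs with marks $(c_i,m_i)$ if and only if it has an arc
$\gamma_i\succ m_i$ at $c_i$ whenever $m_i\ne0$, and $\gamma\succ0$
for all its other arcs $\gamma$.
\end{lem}

\begin{proof}
A closed point lies in the closure of a constructible set exactly when
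it is the special point of a $k[[u]]$-point whose generic point lies
in that set. A germ over $k[[u]]$ is a disjoint union of germs, one at
each point of the special divisor. By Lemma \ref{lem:1}(a), each of
these comes from a morphism $\Spec k[[u,t]]\to V$, which can be taken
to extend the given arc. Conversely, such morphisms at distinct points
together define a germ over $k[[u]]$.
\end{proof}

The next lemma describes what happens when marks collide, and it is
the heart of the argument.

\begin{lem}
\label{lem:3} Let $\cC\to T$ be a family of curves, let $O\subset C_0$
be a finite set containing the singular points, and let $\delta$ be
the colength of the conductor in the normalization $\widetilde C_0$.
Let $\Gamma_1,\ldots,\Gamma_r$ be sections through points of $O$,
disjoint over $T\setminus\{0\}$. Given types $m_1,\ldots,m_r$, let
$\cS$ be the set of germs on the curves $C_s$, $s\ne0$, with marks
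$(\Gamma_i(s),m_i)$.

If $\xi\in\overline\cS$ is a germ on $C_0$ supported in $O$, with arcs
$\gamma_j$, then there are types $m_j'$ such that $\gamma_j\succ m'_j$
and
\begin{equation}
\label{eq:collide} \sum_jA_{B'}(m_j')\le\sum_iA_{B'}(m_i)+(n+1)\delta
\end{equation}
for every admissible $B'$.
\end{lem}

\begin{proof}
We discard the marks of type $0$ and use induction on the degree $d$
of $\xi$. If $d=0$, then $r=0$ and there is nothing to prove. Let
$c_j$ be the points of $\widetilde C_0$ over $O$. For a list
$m'=(m'_j)$, let $\cM(m')$ be the set of germs of degree $d$ on $C_0$
whose pull-back to $\widetilde C_0$ lies in the closure of the set of
germs with marks $(c_j,m'_j)$. This set is closed, and it is non-empty
for only finitely many $m'$. By Lemma \ref{lem:2}, we need a list
satisfying \eqref{eq:collide} with $\xi\in\cM(m')$.

\medskip

Put $M=\sum m_i(E)$. Consider the triples $(s,D,\psi)$, where $s\ne0$,
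$D\ge\sum m_i(E)\Gamma_i(s)$ is a divisor of degree $d$ on $C_s$, and
$\psi:4D\to W$ is a morphism. They form a smooth scheme of dimension
$1+(d-M)+4nd$. The conditions that $\psi^*E_l$ vanish to order at
least $m_i(E_l)$ at $\Gamma_i(s)$ are locally given by $M$ equations.
By \eqref{eq:h}, they force $\psi^*h$ to vanish on
$\sum m_i(E)\Gamma_i(s)$, so its vanishing on $D$ takes $d-M$ further
equations. We add the open conditions that these orders be exact, that
$\psi^*h$ generate the ideal of $D$, and that the unmarked points of
$D$ map to $U$. The resulting scheme $\cP$ maps onto $\cS\cap\cM_d$,
and each of its components has dimension at least $1+4nd-M$.

Choose a component of $\cP$ such that the closure $\cZ$ of its image
contains $\xi$. Let $e$ be the total order of $\psi^*J$ for a general
member of this component. The tangent space at such a member to the
fibre of $\cP\to\cM_d$ lies in the kernel of
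$dx:\psi^*T_W\to\cO_{4D}^n$. This kernel has dimension $e$, as one
sees from the elementary divisors of $dx$. Hence, if $\cZ_0$ is a
component through $\xi$ of the fibre of $\cZ$ over $0$, then
\begin{equation}
\label{eq:lower} \dim\cZ_0=\dim\cZ-1\ge4nd-M-e.
\end{equation}

\medskip

Suppose first that a general $\xi'\in\cZ_0$ is not supported in $O$.
Take a $k[[u]]$-point of $\cM$ with special point $\xi'$ and generic
point in $\cS$. It splits into a part specializing into $O$, which
carries all the marks, and parts specializing to smooth points of
$C_0$ outside $O$. So the restriction of $\xi'$ to $O$ lies in
$\overline\cS$ and has degree less than $d$, while $\gamma\succ0$ for
each remaining arc $\gamma$ of $\xi'$. By induction and Lemma
\ref{lem:2}, we have $\xi'\in\cM(m')$ for some $m'$ satisfying
\eqref{eq:collide}. Since $\cZ_0$ is irreducible, one of these
finitely many closed sets contains $\cZ_0$, and hence $\xi$.

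\medskip

Suppose now that every member of $\cZ_0$ is supported in $O$. On a
dense open subset of $\cZ_0$, the arc at $c_j$ has a fixed type
$m'_j$, a fixed order $d_j$ along $h$ and a fixed order $e_j\le d_j$
along $J$. (All three are zero if there is no arc at $c_j$.) Then
$\sum d_j=d$ and $\cZ_0\subset\cM(m')$. It remains to verify
\eqref{eq:collide}.

Since $E$ has simple normal crossings, the maps
$\Spec k[t]/(t^{4d_j})\to W$ of type $m'_j$ and of order $e_j$ along
$J$ form a set of dimension at most $4nd_j-m'_j(E)$. The maps which
agree with one of them modulo $t^{2d_j}$ form an affine space inside
this set. On that space, composition with $x$ is an affine linear map
with kernel of dimension $e_j$. So the possible values of $x$ modulo
$t^{4d_j}$ form a set of dimension at most $4nd_j-m'_j(E)-e_j$.

To return to $C_0$, let $\cO$ be its semilocal ring at $O$, with
normalization $\widetilde\cO$ and conductor $\mathfrak c$. If
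$(\varphi)$ is a Cartier divisor with pull-back $\sum d_jc_j$, then
any other has the form $(\varphi w)$ with $w\in\widetilde\cO^\times$,
and it depends only on $w$ modulo $\mathfrak c$. So $D$ varies in at
most $\delta$ dimensions. The kernel of
$\cO/(\varphi^4)\to\widetilde\cO/(\varphi^4)$ has dimension at most
$\delta$. Finally, by Lemma \ref{lem:1}(a), $D$ and $x$ leave only
finitely many choices for $z$. Therefore
$$
\dim\cZ_0\le4nd-\sum_j\bigl(m'_j(E)+e_j\bigr)+(n+1)\delta,
$$
and comparison with \eqref{eq:lower} gives
\begin{equation}
\label{eq:dim} \sum_j\bigl(m'_j(E)+e_j\bigr)\le
\sum_im_i(E)+e+(n+1)\delta.
\end{equation}

Take a general $\xi'\in\cZ_0$, and a $k[[u]]$-point of $\cZ$ through
$\xi'$ whose generic point lies in $\cS$ and has total order $e$ along
$J$. Let $B'$ be admissible. For a suitable $v\ge1$, there is a
rational section $\sigma$ of $\cO_W(-vK_W)$ with divisor $vB'+H$,
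where $H$ is effective and avoids the centres of the arcs of $\xi'$.
The function $\rho=\sigma\theta^v$ has divisor $v(B'+J)+H$, so it is
regular on $\{h\ne0\}$. The unmarked generic arcs are centred in $U$,
where $B'$ is effective. Hence Lemma \ref{lem:1}(c) gives
$$
\sum_j\bigl(m'_j(B')+e_j\bigr)\ge\sum_im_i(B')+e.
$$
Subtracting this from \eqref{eq:dim}, we obtain \eqref{eq:collide}.
\end{proof}

We next construct a surface which joins $N_1$ to $N_2$. For $i=1,2$,
take a smooth algebraic curve through a point of $N_i\cap g^{-1}(y)$
which has very high contact with one component of $N_i$, is
transversal to the other components of $E$ through that point, and is
not contained in $\{h=0\}$. It defines an arc $\gamma^{(i)}$ whose
type $\tau_i$ satisfies $A(\tau_i)<0$ and belongs to $N_i$.

Cut $Y$ by $n-2$ general hypersurfaces of large degree containing the
images of the two curves. By Bertini's theorem, we obtain a surface
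which is smooth and contained in $g(U)$, apart from finitely many
points. Grothendieck's connectedness theorem \cite[XIII, 2.1]{Gr} says
that the quotient of a complete local domain of dimension $n$ by $n-2$
elements of its maximal ideal has connected punctured spectrum. It
applies to $\widehat\cO_{Y,y}$, as $Y$ is normal. So the normalization
$S_0$ of our surface has a single point $y_0$ over $y$. We shrink
$S_0$ to an affine neighbourhood of $y_0$ such that
$S_0\setminus\{y_0\}$ is smooth and maps into $g(U)$.

Let $S\to S_0$ be a resolution which is an isomorphism away from
$y_0$, with exceptional curve $R=\bigcup R_\alpha$. The curve $R$ is
connected. After further blow-ups, we may assume that $S$ maps to $W$,
that $\Div_S(h)$ has simple normal crossings near $R$, and that any
two of the $R_\alpha$ meet at most once. We may also assume that
$\gamma^{(i)}$ lifts to an arc which is transversal to one component
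of $R$ and misses the rest of $\Div_S(h)$. Note that $R$ is contained
in $\Div_S(h)$.

\medskip

A {\it weight} is a non-zero vector $\nu=(\nu_\alpha)$ of non-negative
integers supported on one curve $R_\alpha$, or on two which meet. We
write $\mathbf e_\alpha$ for the unit vectors. An {\it arc of weight
$\nu$} is an arc on $S$ which has order $\nu_\alpha$ along each
$R_\alpha$ and misses the other components of $\Div_S(h)$. All these
arcs have the same order $d(\nu)$ along $h$ and the same type
$\tau(\nu)$, and both depend linearly on $\nu$. We denote by $\nu_i$
the weight of $\gamma^{(i)}$, which is a unit vector.

For a power $q$ of $p$, we write
$$
\nu\succ_qm
$$
if $\gamma(t^q)\succ m$ for every arc $\gamma$ of weight $\nu$. Thus
$\nu\succ_1\tau(\nu)$, and
\begin{equation}
\label{eq:frob} \nu\succ_qm\ \Longrightarrow\ \nu\succ_{pq}pm,\qquad
p\nu\succ_qm\ \Longrightarrow\ \nu\succ_{pq}m.
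\end{equation}
The truncations modulo $t^{4d(\nu)}$ of the arcs of weight $\nu$ form
an irreducible variety. By Lemma \ref{lem:2}, the condition
$\gamma(t^q)\succ m$ defines a closed subset of it. As $k$ is
uncountable, we have the following principle.

\medskip

\noindent$(*)$ {\it If every arc $\gamma$ of weight $\nu$ satisfies
$\gamma(t^q)\succ m$ for some pair $(q,m)$ in a given collection, then
$\nu\succ_qm$ for one pair in that collection.}

\begin{lem}
\label{lem:4} Let $\nu$, $\nu'$ and $\nu+\nu'$ be weights, with
$\nu\succ_qm$ and $\nu'\succ_qm'$. Then $\nu+\nu'\succ_qm''$ for a
type $m''$ such that
$$
A(m'')\le A(m)+A(m'),\qquad m''(G)\ge m(G)+m'(G).
$$
If one of $m,m'$ belongs to $N_1$ and the other to $N_2$, then
moreover
\begin{equation}
\label{eq:gain} A(m'')\le A(m)+A(m')-\eta\min\{|A(m)|,|A(m')|\},
\end{equation}
where $\eta>0$ is independent of $\nu,\nu',q,m$ and $m'$.
\end{lem}

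\begin{proof}
Let $\gamma$ have weight $\nu+\nu'$. In \'etale coordinates adapted to
$R$, write $\nu=(a,c)$, $\nu'=(a',c')$ and
$\gamma=(t^{a+a'}w_1(t),t^{c+c'}w_2(t))$. Only a truncation of
$\gamma$ matters, so we may take $w_1$ and $w_2$ to be polynomials.
Consider the family
$$
\bigl(t^a(t-s)^{a'}w_1(t),\ t^c(t-s)^{c'}w_2(t)\bigr).
$$
For $s\ne0$ near $0$, it has an arc of weight $\nu$ at $t=0$ and an
arc of weight $\nu'$ at $t=s$. Substitute $t^q$ and $s^q$ for $t$ and
$s$. Over an \'etale neighbourhood of $s=0$, this gives a family of
germs on $\A^1$ supported on $\{0,s\}$. By Lemma \ref{lem:2}, its
members with $s\ne0$ lie in the closure of the set of germs with marks
$(0,m)$ and $(s,m')$. Lemma \ref{lem:3}, with $\delta=0$, now gives
$\gamma(t^q)\succ m''$, where
\begin{equation}
\label{eq:all} A_{B'}(m'')\le A_{B'}(m)+A_{B'}(m')
\end{equation}
for every admissible $B'$. By $(*)$, we may choose $m''$ independently
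of $\gamma$.

The divisor $B+\lambda G$ is admissible for every rational
$\lambda\ge0$. Taking $\lambda=0$, and then letting
$\lambda\to\infty$, gives the first two inequalities. Next, fix
$\varepsilon_0>0$ such that both divisors $B+\varepsilon_0N_i$ are
admissible. Since $N_1$ and $N_2$ are disjoint, $m''(N_i)=0$ for some
$i$. For this $i$, inequality \eqref{eq:all} reads
$$
A(m'')\le A(m)+A(m')-\varepsilon_0\bigl(m(N_i)+m'(N_i)\bigr).
$$
With \eqref{eq:belong}, this gives \eqref{eq:gain} for
$\eta=\varepsilon_0/b$.
\end{proof}

For a weight $\nu$ and an integer $\kappa\le\tau(\nu)(G)$, we define
\begin{equation}
\label{eq:mu} \mu(\nu,\kappa)=\inf\bigl\{A(m)/q~:~\nu\succ_qm,\
m(G)\ge q\kappa\bigr\},\qquad\mu(\nu)=\mu(\nu,0).
\end{equation}
This is at most $A(\tau(\nu))$, and it is finite by \eqref{eq:upper}.
By \eqref{eq:frob} and Lemma \ref{lem:4}, $\mu$ is subadditive. Hence
$\mu(L\nu,L\kappa)/L$ tends to its infimum as $L\to\infty$. On the
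other hand, \eqref{eq:frob} shows that this quotient is at least
$\mu(\nu,\kappa)$ when $L$ is a power of $p$. It follows that
$\mu(L\nu,L\kappa)=L\mu(\nu,\kappa)$ for all $L\ge1$. So $\mu$ extends
by homogeneity to rational arguments, and it is convex as long as
$\nu$ stays supported on a fixed curve or pair of meeting curves.

\medskip

We still have to show that $\mu$ is negative, and that it does not
jump at the vertices of the dual graph of $R$. The intersection form
on the exceptional curves of any resolution of $S_0$ is negative
definite \cite{Mu}. Hence, for each such curve $R'$, there is a unique
exceptional $\Q$-divisor $\Lambda(R')$ which has intersection number
$-1$ with $R'$ and $0$ with the others. All its coefficients are
positive, because the exceptional curve is connected, and it is
compatible with pull-back. A primitive weight $\nu$ corresponds to a
curve $R_\nu$ on $S$ or on a toric blow-up of $S$, whose general
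transversal arcs have weight $\nu$. We put
$\Lambda(\nu)=\Lambda(R_\nu)$.

\begin{lem}
\label{lem:5} Let $\nu$ be a primitive weight and let $\lambda>0$ be
rational. If $\Lambda(\mathbf e_\alpha)\ge\lambda\Lambda(\nu)$, then
$\mu(\mathbf e_\alpha)\le\lambda\mu(\nu)$.
\end{lem}

\begin{proof}
Let $\nu\succ_qm$, and let $\gamma$ be an arc of weight
$\mathbf e_\alpha$. Start from a toric blow-up of $S$ containing
$R_\nu$, and blow up the centre of $\gamma$ repeatedly. We reach a
surface $S'$ with a last exceptional curve $R_\gamma$ whose general
transversal arcs, suitably parametrized, agree with $\gamma$ on $S$
modulo $t^{4d(\mathbf e_\alpha)}$. At each step, the new divisor
$\Lambda$ is the pull-back of the old one plus the new exceptional
curve. So
$\Lambda(R_\gamma)\ge\Lambda(\mathbf e_\alpha)\ge\lambda\Lambda(\nu)$.

Let $\Lambda_*$ be the sum of the $\Lambda(R')$ over all exceptional
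curves $R'$ of $S'\to S_0$. For a small rational $\varepsilon>0$, put
$$
Q_0=\Lambda(R_\gamma)+2\varepsilon\Lambda_*,\qquad
Q_1=\lambda\Lambda(\nu)+\varepsilon\Lambda_*.
$$
Then $-Q_0$ and $-Q_1$ are ample, and every coefficient of $Q_0-Q_1$
is positive. Take a sufficiently divisible $L$, and let
$f_j\in H^0(S',-LQ_j)\subset\cO(S_0)$, for $j=0,1$, be general members
of very ample subspaces.

The strict transform of $\{f_0=0\}$ is smooth. It meets the
exceptional curves transversally at general points: at $2L\varepsilon$
points on each curve, and at $L$ further points on $R_\gamma$. For
$s\ne0$, the section $f_0+sf_1$ of $\cO(-LQ_1)$ agrees with $sf_1$ on
every exceptional curve. So its zero locus meets these curves
transversally at points independent of $s$: at $L\varepsilon$ points
on each curve, and at $L\lambda$ further points on $R_\nu$. For all
but finitely many $s$, this locus is smooth elsewhere too. Indeed, a
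singularity of $\{f+f_1=0\}$ at a given point of
$S_0\setminus\{y_0\}$ imposes three independent conditions on a member
$f$ of the first subspace. So the bad $f$ lie in a proper closed
subset, which does not contain the line spanned by $f_0$.

Remove the bad values of $s$ from $\A^1$ to obtain $T$, and let $\cC$
be the normalization of $\{f_0+sf_1=0\}\subset S_0\times T$. Its
fibres over $s\ne0$ are the smooth curves just described. The fibre
$C_0$ is a generically reduced Cartier divisor on a normal surface, so
it is reduced. Its normalization is the strict transform of
$\{f_0=0\}$. Let $O\subset C_0$ be the set of points over $y_0$. The
intersection points with the exceptional curves give sections
$\Gamma_i$ through $O$. After an \'etale base change, the part of
$\Div(h)$ passing through $O$ is finite over $T$, and the map
$\cC\to V$ defines a germ over $T$. For $s\ne0$, all its arcs away
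from the $\Gamma_i$ are centred in $U$.

We now compose with the $k$-linear Frobenius morphism
$\cC^{(1/q)}\to\cC$, which lies over $T^{(1/q)}\to T$. This replaces
every arc $\beta(t)$ by $\beta(t^q)$. The new family differs from the
old one only by an automorphism of $k$, so its number $\delta$ does
not depend on $q$. Assign the type $m$ to $L\lambda$ of the sections
on $R_\nu$, and to every other section the type of its own arc. By
Lemma \ref{lem:2}, our germs lie in the closure of the corresponding
set $\cS$. Lemma \ref{lem:3} therefore provides types $m'_j$ for the
branches of the special fibre such that
$$
\sum_jA(m'_j)\le L\lambda A(m)+O(L\varepsilon q)+(n+1)\delta.
$$
Here and below, the implied constants may depend on $S'$, but not on
$\varepsilon$, $L$ or $q$. By \eqref{eq:upper}, each term on the left
is $O(q)$. We may thus discard all but $L$ terms coming from
$R_\gamma$, at a cost of $O(L\varepsilon q)$. The smallest remaining
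term gives a type $m'$ with
$$
\gamma(t^q)\succ m',\qquad
\frac{A(m')}q\le\lambda\frac{A(m)}q+O(\varepsilon)+\frac{(n+1)\delta}{Lq}.
$$
By \eqref{eq:frob}, we can increase $q$ without changing $A(m)/q$.
Choosing first $\varepsilon$ and then $q$, we make the error as small
as we please. This can be done for every $\gamma$, so the lemma
follows from $(*)$.
\end{proof}

We have $\mu(\nu_1)\le A(\tau_1)<0$, and
$\Lambda(\mathbf e_\alpha)\ge\lambda\Lambda(\nu_1)$ for small
$\lambda$. So Lemma \ref{lem:5} shows that $\mu(\mathbf e_\alpha)<0$
for every $\alpha$. Let $\mu_0>0$ be the least of the numbers
$|\mu(\mathbf e_\alpha)|$, $|A(\tau_1)|$ and $|A(\tau_2)|$.

Now let $R_\alpha$ and $R_\beta$ meet, with local equations $w_\alpha$
and $w_\beta$, and let $\nu=a\mathbf e_\alpha+c\mathbf e_\beta$ with
$a,c$ coprime and positive. Comparing intersection numbers, we find
that
$$
\Lambda(\nu)=a\Lambda(\mathbf e_\alpha)+c\Lambda(\mathbf e_\beta)+\Xi,
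$$
where $\Xi$ is the divisor of the ideal $(w_\alpha^c,w_\beta^a)$ on
the toric blow-up. Since $\Xi$ is at most $c$ times the pull-back of
$R_\alpha$, we get
$\Lambda(\nu)\le(a+Cc)\Lambda(\mathbf e_\alpha)$ for an integer $C$
independent of $a$ and $c$. Lemma \ref{lem:5} and subadditivity give
$$
(a+Cc)\mu(\mathbf e_\alpha)\le\mu(a\mathbf e_\alpha+c\mathbf e_\beta)
\le a\mu(\mathbf e_\alpha)+c\mu(\mathbf e_\beta).
$$
Thus $\mu$, on the rational points of the segment from
$\mathbf e_\alpha$ to $\mathbf e_\beta$, is continuous at both ends.
Being convex, it is uniformly continuous there.

\medskip

We can now reach a contradiction. Choose rational numbers $\kappa_i$
with
$$
0<\kappa_i<\tau_i(G),\qquad b\bigl(\tau_i(G)-\kappa_i\bigr)<\mu_0/2.
$$
Consider the polygonal path which runs from $(\nu_1,\kappa_1)$ to
$(\nu_1,0)$, then along edges of the dual graph of $R$ to $(\nu_2,0)$,
and then to $(\nu_2,\kappa_2)$. At all its rational points we have
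$\mu\le-\mu_0$. On each of its segments $\mu$ is uniformly continuous.
For the first and the last, this holds because $\mu(\nu_i,\kappa)$ is
convex on the larger range $\kappa\le\tau_i(G)$.

Let $0<\varepsilon<\mu_0/2$. Subdivide the path at rational points
$P_0,\ldots,P_r$, including its ends and corners, so that $\mu$ varies
by at most $\varepsilon$ on each piece. Take $L$ such that all the
$LP_j$ are integral. By \eqref{eq:frob}, there are a common $q$ and
types $m_j$, allowed in the infimum \eqref{eq:mu} for $LP_j$, such
that
\begin{equation}
\label{eq:near} A(m_j)\le qL\bigl(\mu(P_j)+\varepsilon\bigr)<-qL\mu_0/2.
\end{equation}
So each $m_j$ belongs to $N_1$ or to $N_2$.

Since $\tau_1(N_2)=0$, inequality \eqref{eq:upper} gives
$m_0(G+N_2)\le qL\tau_1(G)$, and hence
$m_0(N_2)\le qL(\tau_1(G)-\kappa_1)$. If $m_0$ belonged to $N_2$, then
\eqref{eq:belong} would give $A(m_0)>-qL\mu_0/2$, contrary to
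\eqref{eq:near}. So $m_0$ belongs to $N_1$, and in the same way $m_r$
belongs to $N_2$. There is therefore an index $j$ such that $m_j$
belongs to $N_1$ and $m_{j+1}$ to $N_2$. Applying Lemma \ref{lem:4} to
these two types and dividing by $qL$, we obtain
$$
2\mu\Bigl(\frac{P_j+P_{j+1}}2\Bigr)\le
\mu(P_j)+\mu(P_{j+1})+2\varepsilon-\frac{\eta\mu_0}2.
$$
By the choice of the subdivision, the left side is at least
$\mu(P_j)+\mu(P_{j+1})-2\varepsilon$. Hence
$\eta\mu_0\le8\varepsilon$, which is false for small $\varepsilon$.
Theorem \ref{thm:1} follows. \qed

\medskip

{\bf Remark.} Lemma \ref{lem:3} does not use the characteristic. Its
error term $(n+1)\delta$ can be removed in Lemma \ref{lem:5} because
Frobenius multiplies all orders of contact by $q$ and leaves $\delta$
unchanged. This is why no rational curves are needed.

\section{Proofs of Theorems \ref{thm:2} and \ref{thm:3}}

For Theorem \ref{thm:2}, we may assume that $Z$ is affine. Let
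$\pi:X'\to X$ be the given log resolution. For a small rational
$\varepsilon>0$, the divisor $-(K_X+\Delta+\varepsilon D)$ is ample,
and one sees on $X'$ that $(X,\Delta+\varepsilon D)$ has the same
non-klt locus as $(X,\Delta)$. So we may assume that $H=-(K_X+\Delta)$
is ample. Write $K_{X'}+\Delta'=\pi^*(K_X+\Delta)$, so that
$\Nklt(X,\Delta)=\pi(\Delta'^{\ge1})$. Let $E'$ be the simple normal
crossing divisor on $X'$, and let $G'\ge0$ be supported on $E'$ with
$-G'$ $\pi$-ample.

We pass to a cone. Choose an ample Cartier divisor $L$ on $X$, and put
$$
Y=\Spec\bigoplus_{j\ge0}H^0(X,jL).
$$
Let $\varpi:W\to X'$ be the total space of the line bundle
$\pi^*\cO_X(-L)$, with zero section $E_0$. The variety $Y$ is normal,
and there is a projective birational morphism $g:W\to Y$, which
factors through the total space of $\cO_X(-L)$. The preimage of the
vertex locus $Z\subset Y$ is $E_0$, on which $g$ restricts to
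$f\circ\pi$. The divisor $E=\varpi^*E'+E_0$ has simple normal
crossings, and
$$
K_W+E_0\sim\varpi^*K_{X'},\qquad E_0\sim-\varpi^*\pi^*L.
$$
For large $j$, the divisor $j\pi^*L-G'$ is ample on $X'$. So
$G=\varpi^*G'+jE_0$ is effective, and $-G$ is $g$-ample.

Put $B=\varpi^*\Delta'+(1-\varepsilon)E_0$, with $\varepsilon>0$ small
and rational. Then
$$
-(K_W+B)\sim_\Q\varpi^*\pi^*(H-\varepsilon L)
$$
is $g$-nef. The components of $B$ with negative coefficient lie over
$\pi$-exceptional divisors, so they are contracted by $g$. Theorem
\ref{thm:1}, applied at a closed point $y\in Z\subset Y$, shows that
$\Delta'^{\ge1}\cap(f\circ\pi)^{-1}(y)$ is connected. Its image under
$\pi$ is $\Nklt(X,\Delta)\cap f^{-1}(y)$, which is therefore connected
as well. This proves Theorem \ref{thm:2}. \qed

\medskip

Theorem \ref{thm:3} is deduced by the argument of
\cite[Theorem 5.50]{KM}. Let $g:W\to X$ be a log resolution, and write
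$$
K_W+P'+B'=g^*(K_X+P+\Delta),
$$
where $P'$ is the strict transform of $P$. Then $K_{P'}+B'|_{P'}$ is
the pull-back of $K_{P^\nu}+\Delta_{P^\nu}$. As
$(P^\nu,\Delta_{P^\nu})$ is klt, $P'$ is disjoint from $B'^{\ge1}$.
Let $y$ be a closed point of $P$. By Theorem \ref{thm:1}, the set
$(P'\cup B'^{\ge1})\cap g^{-1}(y)$ is connected. It meets $P'$, so it
does not meet $B'^{\ge1}$. Hence $g(B'^{\ge1})$ is disjoint from $P$,
and the pair is plt near $P$. We have also shown that the closed
fibres of $P'\to P$ are connected. This map factors through a
surjection onto $P^\nu$, so the finite map $P^\nu\to P$ is bijective.
\qed

\end{document}
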